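\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}

\title{Dynamic Planar Point Location in Sublogarithmic Time\\ with Weighted Splitters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Andersson and Thorup's exponential search trees compose a dynamic search out of static searches among splitters chosen by weight. We give a search of a similar form for non-crossing segments in the plane.

The outcome is an \emph{optimal} search time of $O(\log n/\log\log n)$ for dynamic planar point location with polylogarithmic updates, when the coordinates are integers bounded by a polynomial in $n$. Slopes are arbitrary, and the subdivision need not be connected. More generally, for every update time $\tau$ between $\log^4 n$ and $n$, we show that the best possible search time is $\Theta(\log n/\log\tau)$.

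With polylogarithmic updates, the best previous search time was $O(\log n)$. Sublogarithmic bounds were known for static subdivisions and for special cases such as axis-parallel segments.

For coordinates of any length $w$, we obtain $O(\log n/\log\log n)$ as an amortized search bound, with updates in $O(w\log^{3+\eps}n)$ time.
\end{abstract}

\section{Introduction}

\subsection{The problem}

Point location is the planar counterpart of searching an ordered set. In its dynamic form, we store a set $X$ of $n$ non-vertical segments with pairwise disjoint relative interiors, subject to three operations:
\begin{description}
\item[Search $(X,q)$] Return the first segment met by the ray going straight up from the point $q$, if there is one.
\item[Insert $(X,s)$] Add the segment $s$. The caller guarantees that the interiors stay disjoint.
\item[Delete $(X,s)$] Remove the segment $s$.
\end{description}
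If $X$ consists of the non-vertical edges of a subdivision, then Search finds an edge of the face containing $q$.

Logarithmic search time is optimal if the input is accessed only through comparisons. For integer coordinates, however, the known lower bound with polylogarithmic updates is only $\Omega(\log n/\log\log n)$ \cite{AHR98}, while the best upper bound has been $O(\log n)$. We close this gap. \emph{For coordinates bounded by a polynomial in $n$, we search in $O(\log n/\log\log n)$ worst-case time, with updates in $O(\log^{3+\eps}n)$ time.} Throughout, $\eps>0$ is an arbitrary constant and logarithms are binary.

\subsection{History}

Cheng and Janardan \cite{CJ92} gave a structure with $O(\log^2n)$ search time and $O(\log n)$ update time. Baumgarten, Jung and Mehlhorn \cite{BJM94} reduced the search time to $O(\log n\log\log n)$, and Arge, Brodal and Georgiadis \cite{ABG06} reduced it to $O(\log n)$, both with slower updates. After further progress by Chan and Nekrich \cite{CN18}, Nekrich \cite{Nek21} obtained $O(\log n)$ for all operations in linear space.

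For \emph{static} segments with $w$-bit coordinates, Chan and P\u{a}tra\c{s}cu \cite{CP09} broke the logarithmic barrier with a search time of $O(\min\{\log n/\log\log n,\sqrt{w/\log w}\})$. For dynamic \emph{horizontal} segments, $O(\log n/\log\log n)$ is achievable; see Chan and Tsakalidis \cite{CT18}. For dynamic segments of arbitrary slopes, we know of no earlier structure with $o(\log n)$ search time and polylogarithmic updates, even when $w=O(\log n)$.

Our improvement concerns the search time. Our update time and space exceed Nekrich's by polylogarithmic factors when $w=O(\log n)$.

\subsection{Model of computation}

Endpoints and query points have integer coordinates in $[0,2^w)$, where $w\ge\max\{2,\log n\}$. We use a word RAM with words of at least $w$ bits and the usual instructions, including multiplication and division. Operations on $O(w)$-bit integers take constant time. This includes finding the most significant set bit \cite{FW93}.

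We write $s(x)$ for the height of the segment $s$ at abscissa $x$. Two heights at an integer abscissa are either equal or at least $2^{-2w}$ apart, and slopes are at most $2^w$ in absolute value. Put $\eta=2^{-3w}$, and move each query point $(x,y)$ to $(x+\eta^2,y-\eta)$. This does nothing but settle ties: a segment through the query point counts as above it, a segment owns its left end but not its right end, and segments at the same height are ordered by slope. From now on, $q=(x,y)$ denotes the moved point. It lies on no segment.

Every geometric quantity below is a fixed rational expression in $O(w)$-bit integers. Unless it is zero, its absolute value therefore lies between $2^{-O(w)}$ and $2^{O(w)}$.

\subsection{Techniques and main theorems}

We take one ingredient from the exponential search trees of Andersson and Thorup \cite{AT07}. A dynamic search can be carried out by \emph{static} structures, each built over a few splitters and rebuilt from scratch when these change. The static structures may have any polynomial construction cost. Our splitters, like theirs, are chosen by weight, so that one local search divides the remaining weight by the degree. Andersson and Thorup let the degree grow with the weight and get $O(\log\log n)$ levels. The lower bound rules out so few levels for our problem, so we use one degree $d$ throughout.

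The new difficulty is that a search must visit many ordered lists, one for each node on a path in a segment tree. We make a single descent in weight serve all these lists. When the weight of a region is its area, we get the following.

\begin{theorem}\label{thm:worst}
For every integer $d$ with $2\le d\le 2^w$, there is a point location structure with $O(w/\log d)$ worst-case search time, $d^{O(1)}w^3$ expected amortized update time, and $d^{O(1)}w^3n$ space. If $n$ is a known bound on the number of segments and $w=O(\log n)$, the structure can be made deterministic, with all time bounds worst-case, at the price of a factor $n^\eps$ in space.
\end{theorem}

Taking $d$ to be a small power of $w$ gives $O(w/\log w)$ search time and $O(w^{3+\eps})$ update time. The matching lower bound comes from the following known result.

\begin{theorem}[Alstrup, Husfeldt and Rauhe \cite{AHR98}]\label{thm:ahr}
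Suppose that nodes of a rooted $n$-node tree can be marked and unmarked in time $\tau$ on a machine with $W$-bit words. Then, for some tree, finding the nearest marked ancestor of a node takes $\Omega(\log n/\log(\tau W\log n))$ time in the worst case.
\end{theorem}

\begin{corollary}\label{cor:tight}
Let words and coordinates have $\Theta(\log n)$ bits, and let $\log^4n\le\tau\le n$. Among deterministic point location structures with worst-case update time $O(\tau)$, the best worst-case search time is $\Theta(\log n/\log\tau)$.
\end{corollary}

For long coordinates, area is a poor weight. One would rather count the segments in a region, but that is a range counting problem, for which no sufficiently fast solution is known. Instead we store lower bounds on such counts and let slow searches improve them. The resulting search bound equals the best known static bound in terms of $n$.

\begin{theorem}\label{thm:long}
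For every $w$, there is a point location structure that executes $M$ updates and $Q$ searches, starting from the empty set and storing at most $n$ segments at a time, in expected total time
\[
O\bigl(Q\log n/\log\log n+Mw\log^{3+\eps}n\bigr)
\]
and in $O(nw\log^{2+\eps}n)$ space.
\end{theorem}

We borrow several other ideas. Weighted searches whose costs telescope along a segment tree appear in Preparata's trapezoid method \cite{Pre81} and, dynamically, in the work of Munro and Nekrich \cite{MN19}. Our static structure adapts the normalization and rounding of Chan and P\u{a}tra\c{s}cu \cite{CP09}. Demaine and P\u{a}tra\c{s}cu \cite{DP07} share the progress made by such rounding among the levels of a tree, for dynamic convex hulls. Finally, we use the fact that finding \emph{some} key in an interval is much easier than predecessor search \cite{ABR01,MPP05}. This takes the place of dynamic fractional cascading, which costs $O(\log\log n)$ per list.

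\subsection{Contents}

Section~\ref{sec:ideas} describes the search for arbitrary weights. Section~\ref{sec:worst} uses area as the weight and proves Theorem~\ref{thm:worst} and Corollary~\ref{cor:tight}. Section~\ref{sec:static} supplies the local search structures. Section~\ref{sec:long} proves Theorem~\ref{thm:long}, and Section~\ref{sec:open} states what remains open.

\section{The main ideas and concepts}\label{sec:ideas}

\subsection{Slabs, lists and brackets}

A \emph{slab} is the region between two vertical lines, called its \emph{walls}. A segment \emph{spans} a slab if it meets both walls. A \emph{slab tree} is a rooted tree with degrees $O(d)$ and all leaves at depth $H$. Each node has a slab, which is divided from left to right among its children. We require the following:
\begin{itemize}
\item The root's slab contains all segments and query points, and no segment spans it.
\item No endpoint lies strictly inside the slab of a leaf.
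\item The walls have $O(w)$-bit rational abscissae, and no query point lies on a wall.
\end{itemize}

The \emph{list} $L_v$ of a node $v$ holds the segments that span the slab of $v$ but not that of its parent, sorted from bottom to top. Every list also holds two \emph{sentinels}, the horizontal lines at heights $-1$ and $2^w$. As in any segment tree, a segment belongs to $O(dH)$ lists. Moreover, each segment that meets the vertical line through $q$ belongs to a list on the path from the root to the leaf containing $q$.

A search walks down this path while keeping a \emph{bracket} $(s^-,s^+)$. This is a pair of segments or sentinels that span the current slab and have $q$ between them. The \emph{region} of the bracket is the open trapezoid that they bound in the current slab. A member of the current list is \emph{inside} the bracket if it lies strictly between $s^-$ and $s^+$. Since segments do not cross, this can be tested at any abscissa in the open slab.

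To \emph{tighten} the bracket with a segment inside it, we let that segment replace $s^-$ or $s^+$, according to its side of $q$. The region of the bracket can only shrink during a search.

\subsection{Weighted splitters}

A \emph{gap} of $L_v$ is the open trapezoid between two consecutive members of $L_v$, within the slab of $v$. Each gap $\gamma$ has a \emph{weight} $\omega(\gamma)\ge1$, to be specified later. For now, we assume that the total weight of any sequence of consecutive gaps can be computed in $O(w)$ time.

Fix an integer $I\ge1$. For each \emph{class} $i=0,\dots,I$, we keep a subset of $L_v$ that includes the sentinels. Its members are the \emph{$i$-splitters}. The gaps between two consecutive $i$-splitters form an \emph{$i$-run}, whose weight is the sum of their weights. We maintain two invariants:
\begin{itemize}
\item[(A)] An $i$-run with more than one gap has weight at most $d^i$.
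\item[(B)] Any two adjacent $i$-runs together have weight more than $d^i$.
\end{itemize}
By (A), every member of $L_v$ is a $0$-splitter. The classes need not be nested.

The \emph{upper window} of an $i$-splitter $t$ consists of $t$ and the next $2d$ $i$-splitters above it, or all of those above it if there are fewer. The \emph{lower window} is symmetric. For each non-sentinel splitter, we store both windows in the static structure of the next lemma, mirrored for the lower window. The proofs of the next two lemmas are deferred to Section~\ref{sec:static}.

\begin{lemma}\label{lem:local}
Let $h=\lceil\log d\rceil+6$, or let $d\le w$ and $h=\lceil w/d\rceil+6$. Let $t_0,\dots,t_r$, with $r\le2d$, span a slab in this order from bottom to top. In $d^{O(1)}w$ time and space, we can build a static structure with the following property. Given a query point $(x,y)$ in the slab with $t_0(x)<y<t_r(x)$, it returns in constant time indices $a<b$ such that $t_a(x)<y<t_b(x)$ and
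\[
b=a+1\qquad\text{or}\qquad t_b(x)-t_a(x)\le 2^{6-h}\,(y-t_0(x)).
\]
\end{lemma}

An answer with $b>a+1$ is called a \emph{zoom}.

\begin{lemma}\label{lem:range}
Given a node $v$, a class $i$ and a bracket, we can find an $i$-splitter of $L_v$ inside the bracket, or learn that there is none, in constant time including $O(1)$ dictionary look-ups. The dictionary has $O(w)$-bit keys and $O(w)$ entries per non-sentinel splitter. Adding or removing a splitter takes $O(w)$ time including $O(w)$ dictionary operations.
\end{lemma}

Unless stated otherwise, we use dynamic perfect hashing \cite{DKM94} for the dictionary. It takes linear space, with look-ups in constant worst-case time and updates in constant expected amortized time. This is our only use of randomness.

A \emph{list operation} inserts a segment into a list, deletes one, or changes the weight of one gap. All gaps that it does not touch keep their weights.

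\begin{lemma}\label{lem:update}
A list operation takes $d^{O(1)}Iw$ time, and a list takes $d^{O(1)}Iw$ space per member. The time bound is worst-case, apart from the dictionary operations.
\end{lemma}

\begin{proof}
We keep the list, and each class of splitters, in a balanced search tree. Fix a class $i$. The operation leaves at most two new or reweighted gaps, and they are adjacent. We discard the deleted segment, if any, and make the at most three members bounding these gaps $i$-splitters. Each of these gaps is now a run by itself. Every other run is a part of an old run, so (A) holds.

At most four consecutive runs have changed, so at most five pairs of adjacent runs violate (B). As long as some pair does, we merge it by dropping the splitter in the middle. The merged run has weight at most $d^i$, so (A) still holds. The runs next to each remaining splitter can only get heavier, so no new violation arises. Hence at most five merges restore (B).

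Thus $O(1)$ splitters change in each class. Each change affects $O(d)$ windows, which we rebuild from scratch. Both bounds now follow from Lemmas~\ref{lem:local} and~\ref{lem:range}.
\end{proof}

\subsection{The search}

We first describe how to \emph{locate} $q$ among the $i$-splitters of $L_v$, starting from an $i$-splitter $t$ inside the bracket. Assume that $t$ is below $q$, the other case being symmetric. Let $t=t_0,\dots,t_r$ be its upper window.

If $t_r$ is below $q$, we say that the window \emph{overflows}, and we stop. In this case $r=2d$, since $t_r$ is not the upper sentinel. Otherwise we apply Lemma~\ref{lem:local}, and tighten the bracket with $t_a$ and $t_b$ where they are inside it. After a zoom, we repeat with $t_a$ in place of $t$. Its window reaches at least as high as that of $t$, so it does not overflow. When we get an answer with $b=a+1$, no $i$-splitter is left inside the bracket.

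The full search starts at the root, with the sentinels as its bracket and with class $i=I$. It then performs \emph{rounds} as follows, where $v$ is the current node.
\begin{enumerate}
\item If no member of $L_v$ is inside the bracket, move to the child containing $q$, keep $i$, and end the round. If $v$ is a leaf, return $s^+$ instead.
\item If there is an $i$-splitter inside the bracket, start from it and locate $q$. If its window overflows, increase $i$ by one and end the round. This is a \emph{rise}.
\item If some member of $L_v$ is still inside the bracket, decrease $i$ by one. This is a \emph{fall}.
\end{enumerate}
All three tests use Lemma~\ref{lem:range}, the first and the last with class $0$. Note that the class is \emph{not} reset when we move to a new list.

\begin{lemma}\label{lem:risefall}
\begin{itemize}
\item[(i)] At a fall from class $i$, we have $i\ge1$. The $i$-run containing $q$ has weight at most $d^i$, and the region of the bracket lies between its two splitters.
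\item[(ii)] At a rise to class $i$, the region of the bracket contains gaps of the current list of total weight more than $d^i$.
\end{itemize}
\end{lemma}

\begin{proof}
At a fall, no $i$-splitter is inside the bracket, so the bracket lies between two consecutive $i$-splitters. Some member of the list is inside the bracket, so their run has more than one gap. Hence $i\ge1$, and (A) bounds the weight.

At a rise, the $(i-1)$-splitters $t_0,\dots,t_{2d}$ all lie between $t_0$ and $q$, and so are inside the bracket. They enclose $d$ disjoint pairs of adjacent $(i-1)$-runs. By (B), each pair has weight more than $d^{i-1}$.
\end{proof}

A measure $\mu$ on the plane \emph{certifies} the weights if its total mass is at most $d^I$ and $\omega(\gamma)\le\mu(\gamma)$ for every gap $\gamma$ of every list.

\begin{proposition}\label{prop:search}
Suppose that some measure certifies the weights and that we can move to the right child in constant time. Then the class stays between $0$ and $I$, and the search is correct. A search with $R$ rises takes $O(H+I+R+w/(h-6))$ time.
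\end{proposition}

\begin{proof}
By Lemma~\ref{lem:risefall}(i), the class is never negative. The gaps of one list are disjoint, so their total weight is at most $d^I$. Hence Lemma~\ref{lem:risefall}(ii) excludes a rise beyond $I$. It follows that there are at most $I+R$ falls.

At most $H+1$ rounds end in step~1. Any other round without a rise or a fall is followed by one that ends in step~1. So there are $O(H+I+R)$ rounds, each taking constant time apart from its zooms.

To count the zooms, consider $g=s^+(x)-s^-(x)$. This quantity never increases, and it lies between $2^{-O(w)}$ and $2^w+1$. Whenever we apply Lemma~\ref{lem:local}, the segment $t_0$ is inside the bracket or on its boundary, so its vertical distance from $q$ is at most $g$. A zoom therefore divides $g$ by at least $2^{h-6}$. Thus the whole search has $O(w/(h-6))$ zooms.

We leave a node only when no member of its list is inside the bracket. At the end, therefore, no segment meets the vertical line through $q$ between $s^-$ and $s^+$. So $s^+$ is the answer, where the upper sentinel means that there is no segment above $q$.
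\end{proof}

Since the class starts at $I$, each rise from $i-1$ to $i$ is preceded by a fall from $i$ to $i-1$. We call the latest such fall its \emph{partner}. Different rises have different partners. It remains to choose weights that make rises impossible or rare.

\section{Worst-case point location}\label{sec:worst}

In this section we prove Theorem~\ref{thm:worst} and Corollary~\ref{cor:tight}.

\subsection{Weighing by area}

We use a fixed slab tree, namely the complete $d$-ary tree of height $H=\lceil w/\log d\rceil$ whose leaves are the slabs of width one between abscissae $0$ and $d^H$. The child containing $q$ is found by arithmetic. Only the lists that hold a non-sentinel are stored, and we reach them through the dictionary.

Every gap has area at least $2^{-cw}$, for some constant $c$. Let $\mu$ be $2^{cw}$ times area, restricted to the part of the root's slab between the sentinels, and put $\omega(\gamma)=\mu(\gamma)$. A sequence of consecutive gaps then has the weight of one trapezoid, which we compute in constant time. The total mass is $2^{O(w)}$, so $\mu$ certifies the weights for some $I=O(w/\log d)$.

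\begin{lemma}\label{lem:norise}
With these weights, no search has a rise.
\end{lemma}

\begin{proof}
Consider a rise to class $i$. At its partner, the region of the bracket had measure at most $d^i$, by Lemma~\ref{lem:risefall}(i). The region has only shrunk since then. But at the rise it has measure more than $d^i$, by Lemma~\ref{lem:risefall}(ii).
\end{proof}

Take $h=\lceil\log d\rceil+6$. By Proposition~\ref{prop:search}, a search takes $O(w/\log d)$ time. An update consists of $O(dH)$ list operations. By Lemma~\ref{lem:update}, it takes $d^{O(1)}HIw=d^{O(1)}w^3$ time, and the same bound holds for the space per segment.

Now let $w=O(\log n)$ for a known bound $n$. The dictionary keys then have $O(\log n)$ bits. We store them in a trie of constant depth whose nodes are arrays of length at most $n^\eps$, initialized lazily in constant time. This dictionary is deterministic, takes constant worst-case time per operation, and uses $O(n^\eps)$ space per entry. Nothing else in the structure is randomized or amortized. \textbf{This proves Theorem~\ref{thm:worst}, subject to Lemmas~\ref{lem:local} and~\ref{lem:range}.}

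\subsection{Optimality}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
For the upper bound, we have $w^3=O(\tau^{3/4})$. So we can apply Theorem~\ref{thm:worst} with $d$ a small constant power of $\tau$.

For the lower bound, we recall the standard reduction from marked ancestors. Number the leaves of the given tree from left to right. A node of height $j$ whose descendant leaves are $a,\dots,b$ is represented by the segment from $(a,j)$ to $(b+1,j)$, and this segment is stored while the node is marked. The segments have disjoint interiors and $O(\log n)$-bit coordinates. A search from $(a,j)$ returns the nearest marked ancestor of the node, counting the node itself. Now apply Theorem~\ref{thm:ahr}, noting that $\log(\tau W\log n)=O(\log\tau)$.
\end{proof}

\section{Static search structures}\label{sec:static}

In this section we prove the two deferred lemmas.

\subsection{Searching a window}

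\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $\alpha_k$ and $\beta_k$ be the heights of $t_k$ above $t_0$ on the left and right walls. Both sequences are non-negative and non-decreasing. Let $\theta\in(0,1)$ be the relative position of $x$ between the walls, and put
\[
f_k=t_k(x)-t_0(x)=(1-\theta)\alpha_k+\theta\beta_k,\qquad \delta=y-t_0(x).
\]
We have to place $\delta$ in the increasing sequence $0=f_0,\dots,f_r$. We know that $0<\delta<f_r$ and that $\delta$ equals no $f_k$.

\emph{Finding the scale.} Compute $e_1=\lceil\log(\delta/(1-\theta))\rceil$ and $e_2=\lceil\log(\delta/\theta)\rceil$. Both are $O(w)$ in absolute value. Two tables of length $O(w)$ give the last index with $\alpha_k\le2^{e_1}$ and the last index with $\beta_k\le2^{e_2}$. Let $m$ be the smaller of these two indices. Then
\[
f_m\le(1-\theta)2^{e_1}+\theta2^{e_2}<4\delta .
\]
If $m<r$, then $\alpha_{m+1}>2^{e_1}$ or $\beta_{m+1}>2^{e_2}$, and in either case $f_{m+1}>\delta$. So if $f_m<\delta$, we return $(m,m+1)$. From now on, $\delta<f_m<4\delta$.

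\emph{Normalizing and rounding.} For $0\le k\le m$, let $A_k=\alpha_k/\alpha_m$ and $B_k=\beta_k/\beta_m$, where $0/0$ is read as $0$. These numbers lie in $[0,1]$ and depend on the query only through $m$. With $\lambda=(1-\theta)\alpha_m/f_m\in[0,1]$, we have
\[
z_k:=f_k/f_m=\lambda A_k+(1-\lambda)B_k .
\]
Let $z=\delta/f_m$, so that $0=z_0<z<z_m=1$.

Round $A_k,B_k,\lambda,z$ down to multiples $\tilde A_k,\tilde B_k,\tilde\lambda,\tilde z$ of $\rho=2^{-h}$, and put $\tilde z_k=\tilde\lambda\tilde A_k+(1-\tilde\lambda)\tilde B_k$. The sequence $\tilde z_k$ is non-decreasing, and $|\tilde z_k-z_k|\le2\rho$. Hence
\begin{equation}\label{eq:err}
\bigl|(\tilde z_k-\tilde z)-(z_k-z)\bigr|\le3\rho .
\end{equation}
Let $a$ be the first index with $\tilde z_a\ge\tilde z-3\rho$, and let $b$ be the last index with $\tilde z_b\le\tilde z+3\rho$. They exist by \eqref{eq:err} for $k=m$ and $k=0$. Also by \eqref{eq:err},
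\[
z_k<z\ \text{ for }k<a,\qquad z_k>z\ \text{ for }b<k\le m,\qquad z_a\ge z-6\rho,\qquad z_b\le z+6\rho .
\]

We now compare $z$ exactly with $z_a$ and $z_b$. If $z<z_a$, then $a\ge1$ and we return $(a-1,a)$. Otherwise, if $z>z_b$, then $b<m$ and we return $(b,b+1)$. In the remaining case, $z_a<z<z_b$, and we return $(a,b)$. This answer is valid because
\[
f_b-f_a\le12\rho f_m<48\rho\,\delta<2^{6-h}\delta .
\]

\emph{Computing $a$ and $b$.} These indices depend only on $m$, $\tilde\lambda$ and $\tilde z$. If $h=\lceil\log d\rceil+6$, there are $O(d^3)$ such triples, and we tabulate the answers.

If $h=\lceil w/d\rceil+6$, we use packed arithmetic, as in fusion trees \cite{FW93}. For each $m$, we pack the integers $2^h\tilde A_k$ into one number and the integers $2^h\tilde B_k$ into another, using fields of $2h+4$ bits. These numbers have $O(dh)=O(w)$ bits. We multiply them by $2^h\tilde\lambda$ and $2^h(1-\tilde\lambda)$, respectively, and add the products. This yields all the integers $4^h\tilde z_k$ at once. One subtraction, with a test bit on top of each field, compares them all with a common threshold. The outcomes are monotone in $k$, so one most-significant-bit operation finds the index where they change. We do this once for $a$ and once for $b$.

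In both cases, the preprocessing takes $d^{O(1)}w$ time and space.
\end{proof}

\subsection{Prefixes and hashing}

\begin{proof}[Proof of Lemma~\ref{lem:range}]
Let $x_v$ be the middle abscissa of the slab of $v$. Give each segment or sentinel $s$ that spans this slab the key $\lfloor2^{c'w}(s(x_v)+1)\rfloor$, written with a fixed number $O(w)$ of bits. For a large enough constant $c'$, the keys are distinct and follow the vertical order. This also applies to $s^-$ and $s^+$, whether or not they belong to $L_v$. So the task is to find a stored key in an integer interval $[k_1,k_2]$.

For each prefix $\pi$ of the key of a non-sentinel $i$-splitter, the dictionary maps $(v,i,\pi)$ to the lowest and the highest such splitter with this prefix. The case $k_1>k_2$ is trivial, and the case $k_1=k_2$ takes one look-up. Otherwise, let $\pi$ be the longest common prefix of $k_1$ and $k_2$. The interval contains a stored key exactly when the highest key with prefix $\pi0$ is at least $k_1$ or the lowest key with prefix $\pi1$ is at most $k_2$. This takes two look-ups.

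A splitter affects only the entries of its own $O(w)$ prefixes. When it is removed, its two neighbors in its class supply the new values.
\end{proof}

\textbf{Theorem~\ref{thm:worst} and Corollary~\ref{cor:tight} are now fully proved.}

\section{Long coordinates}\label{sec:long}

In this section we prove Theorem~\ref{thm:long}. We have to make the three terms $H$, $I$ and $w/(h-6)$ of Proposition~\ref{prop:search} independent of $w$. For the last term, we take $h=\lceil w/d\rceil+6$, which makes it $O(d)$.

We work in \emph{phases}. A phase that starts with $n_0$ segments inserts them into an empty structure and then lasts for $\lfloor n_0/2\rfloor+1$ updates. It may contain any number of searches. The number $N=2n_0+16$ bounds the number of insertions in the phase. We take $d=\max\{2,\lfloor\log^{\kappa}N\rfloor\}$ for a small constant $\kappa>0$.

\subsection{A weight-balanced slab tree}

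We trim the $k$th segment inserted in the phase by $k\eta^2/(N+1)$ in abscissa at both ends. No query abscissa falls in a trimmed part, so no answer changes. All endpoints now have distinct abscissae.

The walls are at $0$, at $2^w$, and at all endpoints inserted so far in the phase, including those of deleted segments. The tree is a standard weight-balanced multiway tree, as in \cite{AV03,AT07}. It has height $H=\lceil\log_d(2N+1)\rceil$ and starts as a single path.

Before a segment is inserted, each of its endpoints splits a leaf in two. Going upwards, we then split each node of height $j\ge1$ that has reached $2d^j$ leaves. Its children have fewer than $2d^{j-1}$ leaves each, so we can cut their sequence into two parts with between $d^j/2$ and $3d^j/2$ leaves each. Consequently the root never splits, all degrees are at most $4d$, and there are $O(N/d^j)$ splits at height $j$.

\begin{lemma}\label{lem:tree}
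The updates of a phase cause $O(NdH)$ list operations and create $O(NdH)$ gaps.
\end{lemma}

\begin{proof}
Apart from splits, an update causes $O(dH)$ list operations. When a node $v$ of height $j$ splits, only the lists of its two parts and of their children are affected. Their new contents come from the old lists of $v$ and its children, and we rebuild them by list operations.

A segment in the list of a node has an endpoint inside the slab of the parent, and these endpoints lie on distinct walls. So $L_v$ has $O(d^{j+1})$ members, and each of the $O(d)$ children has a list with $O(d^j)$ members. The split thus causes $O(d^{j+1})$ list operations, which gives $O(Nd)$ for each height. Finally, a list operation creates at most two gaps, and a new list starts with one.
\end{proof}

We keep the walls in an exponential search tree \cite{AT07}, which supports predecessor searches and updates on integer keys in $O(\sqrt{\log N/\log\log N})$ time and linear space. One such search finds the leaf containing $q$. Parent pointers then give the whole search path in $O(H)$ time.

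\subsection{Learning the weights}

Every gap gets weight $1$ when it is created. This includes the gaps formed by inserting or deleting a segment, whatever the weights of the gaps they replace. Sums of weights are kept in the search trees of the lists.

For the analysis only, we place a \emph{token} inside each gap when the gap is created. Tokens stay where they are until the phase ends, even if their gaps disappear. Let $\mu$ count tokens. By Lemma~\ref{lem:tree}, there are $O(NdH)$ tokens in all, so we can fix $I=O(\log N/\log d)$ such that the total mass never exceeds $d^I$.

After each search, we do the following for every rise in it. Suppose that the rise was to class $i$ and that its partner took place at the node $u$. We find the gap $\gamma$ of $L_u$ that contains $q$, and set
\begin{equation}\label{eq:raise}
\omega(\gamma)\leftarrow\max\{\omega(\gamma),\,d^i+1\}.
\end{equation}
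A stack of falls identifies the partners in constant time per round.

\begin{lemma}\label{lem:learn}
The measure $\mu$ certifies the weights at all times. Moreover, all the searches of a phase together have $O(NdHI)$ rises.
\end{lemma}

\begin{proof}
A new gap has weight $1$ and contains a token, and no gap ever loses a token. So certification can only fail through \eqref{eq:raise}. Assume that it holds at the start of a search. Consider a rise to class $i$ at a node $v$, with its partner at $u$, and let $\gamma$ be as above.

By Lemma~\ref{lem:risefall}(i), the $i$-run of $L_u$ containing $q$ has weight at most $d^i$ and encloses the bracket from the partner onwards. Since $\gamma$ belongs to this run,
\begin{equation}\label{eq:light}
\omega(\gamma)\le d^i\quad\text{before the search.}
\end{equation}
By Lemma~\ref{lem:risefall}(ii), the region of the bracket at the rise contains gaps of $L_v$ of total weight more than $d^i$. These cannot all belong to that run, so $v\ne u$.

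The search had therefore left $u$ before the rise. At the moment it left, no member of $L_u$ was inside the bracket, so the region of the bracket lay in $\gamma$. Hence the gaps of $L_v$ just mentioned are disjoint subsets of $\gamma$. Their weights are certified, so together they hold more than $d^i$ tokens. Thus $\mu(\gamma)\ge d^i+1$, and \eqref{eq:raise} preserves certification.

Charge the rise to the pair $(\gamma,i)$. No other rise of the same search is charged to this pair. Otherwise there would be two falls from class $i$ at $u$, and between them a rise at $u$ with its partner at $u$, which we have just excluded. No rise of a later search is charged to the pair either, since after \eqref{eq:raise} the inequality \eqref{eq:light} fails for as long as $\gamma$ exists. So there are at most $I$ rises per gap created, and Lemma~\ref{lem:tree} gives the bound.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:long}}

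Consider a phase with $Q'$ searches. By Proposition~\ref{prop:search} and Lemma~\ref{lem:learn}, the searches themselves take
\[
O\bigl(Q'(H+I+d)+NdHI\bigr)=O\bigl(Q'\log N/\log\log N+NdHI\bigr)
\]
time. The updates and the assignments \eqref{eq:raise} cause $O(NdHI)$ list operations. By Lemma~\ref{lem:update}, these take expected total time
\[
N\,d^{O(1)}HI^2w=O(Nw\log^{3+\eps}N),
\]
provided that $\kappa$ is small enough. This also covers the maintenance of the slab tree. The space is $N\,d^{O(1)}HIw=O(Nw\log^{2+\eps}N)$.

In the first phase, the structure is empty until the single update that ends it. Every later phase is preceded by a phase with $\Omega(N)$ updates, to which we charge the terms that do not involve $Q'$. \textbf{This proves Theorem~\ref{thm:long}.}

\section{An open problem}\label{sec:open}

For $O(\log n)$-bit coordinates, Corollary~\ref{cor:tight} determines the search time for every update time from $\log^4n$ to $n$. For longer coordinates, our $O(\log n/\log\log n)$ bound is only amortized, and our update time grows with $w$. Can this search time be achieved in the worst case for every $w$, with an update time polylogarithmic in $n$ alone, and preferably in linear space? By the argument of Lemma~\ref{lem:norise}, a worst-case bound would follow from any measure of total mass $n^{O(1)}$ that gives every gap mass at least one and can be maintained efficiently on gaps. We do not know of such a measure.

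\end{document}
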